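\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Assumption,style=definition,sibling=theorem]{assumption}
\declaretheorem[name=Remark,style=remark,sibling=theorem]{remark}

\newcommand{\apsp}{\textup{\textsf{APSP}}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\BMM}{\mathsf{BMM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\proofpart}[1]{\medskip\noindent\textbf{#1}\ }

\title{Undirected Shortest Paths: No Logarithm Needed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Computing all distances in an unweighted undirected graph is a textbook application of fast matrix multiplication. Since the early 1990s the best known running time has been $O(\MM(n)\log n)$, where $\MM(n)$ is the time to multiply two $n\times n$ matrices of small integers [Seidel; STOC~'92], [Galil, Margalit; Inf.\ Comput.~'97]. The problem is at least as hard as a single Boolean matrix product, but both algorithms pay for full-size products at each of $\log n$ distance scales.

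We remove the logarithm. We give a deterministic algorithm that computes all distances in $O(\MM(n))$ time, under the standard assumption that $\MM(n)/n^{2+\delta}$ is nondecreasing for some constant $\delta>0$. If only Boolean products are allowed, the algorithm has overhead $O(\log\log\log n)$ in place of $O(\log n)$. It never squares the graph. It runs a breadth-first search from every vertex and groups the steps of these searches into products of suitable sizes.
\end{abstract}

\section{Introduction}

How many matrix products does it take to explore a graph? For many basic tasks the answer is a constant. Detecting a triangle takes one product. Computing the transitive closure appears to need $\log n$ squarings, but a better organization of the work brings its cost down to that of a single product, up to a constant factor~\cite{FM71,Mun71}. Results of this kind show that all of the difficulty of a problem lies in matrix multiplication, whatever the cost of matrix multiplication may be.

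In this paper we study \textsf{All-Pairs Shortest Paths} (\apsp{}) in unweighted undirected graphs: given a graph on $n$ vertices, compute the distance between every two of them. Breadth-first search from each vertex takes $O(n^3)$ time. In the other direction, the Boolean product of two $n\times n$ matrices can be read off the pairs at distance two in a graph on $3n$ vertices. Write $\MM(n)$ and $\BMM(n)$ for the time to multiply $n\times n$ matrices of small integers and Boolean matrices, respectively.

The first truly subcubic algorithm for \apsp{} is due to Alon, Galil and Margalit~\cite{AGM97}. Soon afterwards, Seidel~\cite{Sei95} and Galil and Margalit~\cite{GM97} solved the problem with $O(\log n)$ matrix products. Seidel's algorithm recurses on the square of the graph, and recovers the last bit of every distance with one more integer product. The algorithm of Galil and Margalit is more involved, but needs only Boolean products. Shoshan and Zwick~\cite{SZ99} later extended this approach to small integer weights.

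These results determine the exponent of \apsp{}, but they leave it a factor of $\log n$ away from matrix multiplication. To our knowledge, this factor has not been improved since. It is built into the method: there are $\log n$ distance scales, and the graph has $n$ vertices at every one of them. Nor does the usual way of shrinking the graph remove it. The standard bound on the size of a set hitting a shortest path for each pair at distance $r$ is $O((n/r)\log n)$, which is of no use until $r$ exceeds $\log n$.

We show that the factor is unnecessary. Our results hold under a common growth condition on the cost of multiplication (Assumption~\ref{ass:growth}), which is met by every bound of the form $n^{\tau}(\log n)^{\beta}$ with $\tau>2$ and $\beta\ge 0$.

\begin{restatable}{theorem}{thmint}\label{thm:int}
If $\MM(n)/n^{2+\delta}$ is nondecreasing for some constant $\delta>0$, then \apsp{} in unweighted undirected graphs can be solved deterministically in $O(\MM(n))$ time.
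\end{restatable}

The same bound follows for the diameter, the radius, all eccentricities and the sum of all distances. Our algorithm does not work scale by scale. We cover the graph by overlapping pieces, each of which is swept by every breadth-first search in a few large steps and a rapidly decaying sequence of small ones. A small step has a sparse outcome, so it can be compressed and carried out as one row of a small matrix product. A queueing rule ensures that there are always enough similar steps to fill such a product.

Integer arithmetic is needed only for the compression. Replacing it by hashing gives a reduction to Boolean matrix multiplication, and narrows the gap to the lower bound above from $\log n$ to $\log\log\log n$.

\begin{restatable}{theorem}{thmbool}\label{thm:bool}
If $\BMM(n)/n^{2+\delta}$ is nondecreasing for some constant $\delta>0$, then \apsp{} in unweighted undirected graphs can be solved deterministically in $O(\BMM(n)\log\log\log n)$ time.
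\end{restatable}

\begin{remark}
Both theorems are black-box reductions, and neither changes the exponent of \apsp{}. We avoid the notation $n^{\omega+o(1)}$ because it hides the factor in question. The best known bound on the exponent of matrix multiplication is $\omega\le 9/4$~\cite{Ope26a}, and a recent preprint announces that this is the exact value~\cite{Ope26b}. Our proofs use neither statement.
\end{remark}

\subsection{Additional Related Work}

Closest in technique is the recent work of Saha, Xu and Ye~\cite{SXY26}. They reduce shortest paths from $\sigma$ sources in unweighted undirected graphs to the Boolean product of a $\sigma\times n$ matrix and an $n\times n$ matrix, with $n^{o(1)}$ overhead. Their algorithm also advances many searches through the clusters of a decomposition, using one product for the searches that are waiting at a cluster. To make the overhead constant, we need a cover that controls the \emph{sizes} of the layers inside each piece, and steps whose cost depends on these sizes.

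The other ingredients have the following origins. We split pieces by the rule that Indyk~\cite{Ind01} introduced for nearest neighbor search in $\ell_\infty$, a relative of the region growing of Awerbuch and Peleg~\cite{AP90}. Compressing a product whose output is sparse is a known idea, both by linear sketches~\cite{IS09,BGGW25} and by hashing~\cite{Lin11}. We account for the products as Akmal and Fischer~\cite{AF26} do for node-weighted triangle detection: a class of items with frequency $s$ pays for square products of dimension about $s$, and the growth of $\MM(s)/s^2$ bounds the total by one large product. Our starting point is the additive approximation of Dor, Halperin and Zwick~\cite{DHZ00}.

For directed or arbitrarily weighted graphs the known exponents are larger, see~\cite{Zwi02,AV26}. In linear algebra, a logarithmic overhead of the same kind was removed for the characteristic polynomial by Neiger and Pernet~\cite{NP21}.

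\section{Preliminaries}

We work on a word RAM with $\Theta(\log n)$-bit words. Logarithms are to base two, and $\Ot$ hides powers of $\log n$. The input graph is $G=(V,E)$ with $V=\{1,\dots,n\}$, and $d(u,v)$ is the distance between $u$ and $v$. We write $\Gamma(X)$ for the set of vertices with a neighbor in $X$, and $A_P$ for the adjacency matrix of the subgraph induced by $P$. The \emph{layers} of a source $u$ are the sets $L_u(t)=\{v: d(u,v)=t\}$.

Let $\MM(n)$ bound the running time of a deterministic algorithm that multiplies two $n\times n$ matrices with entries in $\{0,\dots,n\}$, and let $\BMM(n)$ do the same for the Boolean product. We prove both theorems at once. In the \emph{integer case} put $T=\MM$ and $\ell=1$. In the \emph{Boolean case} put $T=\BMM$ and $\ell=\max\{1,\log\log\log n\}$. The goal is a running time of $O(\ell\cdot T(n))$. Decreasing $\delta$ if necessary, we can restate the hypothesis of the theorems as follows.

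\begin{assumption}\label{ass:growth}
There is an integer $g\ge 4$ such that, with $\eps=1/g$, the function $T(n)/n^{2+4\eps}$ is nondecreasing.\footnote{Conditions of this type are customary when a problem is reduced to matrix multiplication with constant overhead, see for example~\cite{BH74,NP21}. The condition concerns the chosen upper bound $T$, and is not a claim about the true complexity of multiplication.}
\end{assumption}

All hidden constants may depend on $g$. Throughout we let
\[
\rho=1+\eps \qquad\text{and}\qquad \mu=T(n)/n^{2+2\eps}.
\]
By Assumption~\ref{ass:growth} we have $\mu=\Omega(n^{2\eps})$, and $T(q)\le\mu q^{2+2\eps}$ for all $q\le n$. In particular, any computation that takes $\Ot(n^{2+\eps})$ time is within our budget. Since $T(n)/n$ is nondecreasing, we can treat connected components separately. So we assume that $G$ is connected and $n\ge2$.

In the integer case we fix a prime $p$ with $n<p\le n^{O(1)}$, found by a sieve, and multiply matrices over $\F_p$.

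\begin{lemma}\label{lem:rect}
Let $q\le n$ and $a,b\ge q$. A $q\times a$ matrix can be multiplied by an $a\times b$ matrix in $O(\mu\, ab\, q^{2\eps})$ time, over $\F_p$ in the integer case and over the Boolean semiring in the Boolean case.
\end{lemma}
\begin{proof}
The product splits into $O(ab/q^2)$ products of $q\times q$ matrices, so it is enough to compute each of these in $O(\mu q^{2+2\eps})$ time. This is immediate in the Boolean case. In the integer case, if $q\le n^{2\eps}$, then the schoolbook method takes $O(q^3)\le O(\mu q^2)$ time. Otherwise each entry has $O(1)$ digits in base $q$, and $O(1)$ integer products with entries below $q$ suffice.
\end{proof}

We use two published algorithms.

\begin{lemma}[Dor, Halperin, Zwick~\cite{DHZ00}]\label{lem:dhz}
For every constant integer $k\ge2$, one can deterministically compute in $\Ot(n^{2+1/k})$ time estimates $\tilde d$ such that $d(u,v)\le\tilde d(u,v)\le d(u,v)+2(k-1)$ for all $u,v\in V$.
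\end{lemma}

\begin{lemma}[Transposed Vandermonde systems~\cite{KL88}]\label{lem:vand}
Given a set $S$ of nonzero elements of $\F_p$ and the sums $\sum_{v\in S}y_v v^j$ for $0\le j<|S|$, one can deterministically recover the values $y_v\in\F_p$ in $\Ot(|S|)$ time.
\end{lemma}

We apply Lemma~\ref{lem:dhz} once, with $k=g$. Let $h=2g$, and call
\[
b_u(v)=\lfloor \tilde d(u,v)/h\rfloor
\]
the \emph{band} of $v$ with respect to $u$. The estimates have error at most $h-2$, so
\begin{equation}\label{eq:lip}
|b_u(x)-b_u(y)|\le 1\qquad\text{for every edge } xy\in E .
\end{equation}
Define the \emph{window} $W_u(i)=\{v: b_u(v)\in\{i,i+1\}\}$, and let $i(t)=\lfloor (t-1)/h\rfloor$. If $d(u,v)\in\{t-1,t,t+1\}$, then $t-1\le\tilde d(u,v)\le t-1+h$. Therefore
\begin{equation}\label{eq:window}
L_u(t)\cup\Gamma(L_u(t))\subseteq W_u(i(t)).
\end{equation}
The windows are thus known in advance, and tell us roughly where each step of each search will take place.

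\section{Computing All Distances}

Consider first an idealized graph in which, from every source, the layer sizes decay geometrically on both sides of the largest layer. One step of breadth-first search multiplies the indicator vector of a layer by the adjacency matrix. If the window of this step has $s$ vertices, then the result has at most $s$ nonzero entries, at positions known beforehand. It is therefore determined by $s$ linear measurements, and we may replace the adjacency matrix by a precomputed matrix with only $s$ columns. Now collect $s$ such steps from different sources. Together they form the product of an $s\times n$ matrix and an $n\times s$ matrix, so each step costs
\[
O\left(\frac1s\cdot\frac ns\cdot\MM(s)\right)\le O\left(\frac{\MM(n)}{n}\cdot\Big(\frac sn\Big)^{2\eps}\right).
\]
Summing over the layers gives a geometric series. Each source costs $O(\MM(n)/n)$, as we want.

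A general graph need not look like this, as a long path shows. Our first lemma covers any graph by pieces that do, from all sources at once. The pieces may overlap, and their total size may exceed $n$. We can afford this because a piece $P$ will cost only $O((|P|/n)^{\rho})$ times the total budget.

\begin{lemma}\label{lem:cover}
In $\Ot(n^{2+\eps})$ time we can compute a family $\cP$ of nonempty vertex sets, called \emph{pieces}, with the following properties.
\begin{enumerate}
\item[(i)] Every edge has both endpoints in a common piece.
\item[(ii)] $\sum_{P\in\cP}|P|^{\rho}\le n^{\rho}$.
\item[(iii)] For every $P\in\cP$ and $u\in V$ there is an integer $z$ such that, for all integers $i$,
\[
|\{v\in P: b_u(v)=i\}|\le 2|P|\cdot 2^{-\rho^{|i-z|-1}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonempty set $Q\subseteq V$ and a source $u$. Let $\alpha_{<i}$ be the fraction of vertices $v\in Q$ with $b_u(v)<i$, and define $\alpha_{\le i}$, $\alpha_{>i}$ and $\alpha_{\ge i}$ likewise. The \emph{cut} at $i$ has the two sides
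\[
Q^-=\{v\in Q: b_u(v)\le i\},\qquad Q^+=\{v\in Q: b_u(v)\ge i\}.
\]
We call the cut \emph{good} if $\alpha_{<i}>0$, $\alpha_{>i}>0$, and at least one of the inequalities
\[
\alpha_{\le i}^{\rho}\le\alpha_{<i},\qquad \alpha_{\ge i}^{\rho}\le\alpha_{>i}
\]
holds. Both sides of a good cut are nonempty proper subsets of $Q$. By~\eqref{eq:lip}, every edge inside $Q$ lies inside one of them. If the first inequality holds, then $\alpha_{\le i}^\rho+\alpha_{\ge i}^\rho\le\alpha_{<i}+\alpha_{\ge i}=1$, and the second case is symmetric. So every good cut satisfies
\begin{equation}\label{eq:cut}
|Q^-|^\rho+|Q^+|^\rho\le|Q|^\rho .
\end{equation}
We call the following procedure on $V$.

\medskip
\begin{algorithmic}[1]
\Procedure{Cover}{$Q$}
  \State Let $N=|Q|$
  \ForAll{$u\in V$}
    \While{$Q$ has a good cut for $u$}\label{line:test}
      \State Call \textsc{Cover} on the smaller side, and replace $Q$ by the other side
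      \If{$|Q|<N/2$} call \textsc{Cover} on $Q$ and \Return \EndIf
    \EndWhile
  \EndFor
  \State Output $Q$ as a piece
\EndProcedure
\end{algorithmic}

\proofpart{Correctness.}
The pieces arise from $\{V\}$ by repeatedly replacing a set by the two sides of a good cut. This gives (i), and by~\eqref{eq:cut} also (ii).

For (iii), fix a piece $P$ and a source $u$. In the call that outputs $P$, let $Q$ be the current set when the loop for $u$ ends. Then $P\subseteq Q$, we have $|Q|\le N\le 2|P|$, and $Q$ has no good cut for $u$. Choose a median band $z$ of $Q$, so that $\alpha_{<z}\le 1/2$ and $\alpha_{>z}\le1/2$. We claim that
\[
\alpha_{<z-j}\le 2^{-\rho^j}\qquad\text{for all } j\ge0 .
\]
This holds for $j=0$. Let $j\ge1$ and $i=z-j$. There is nothing to prove if $\alpha_{<i}=0$. Otherwise, since $\alpha_{>i}\ge\alpha_{\ge z}\ge 1/2$ and the cut at $i$ is not good, induction gives
\[
\alpha_{<i}<\alpha_{\le i}^\rho=\alpha_{<z-(j-1)}^\rho\le 2^{-\rho^j}.
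\]
By symmetry, $\alpha_{>z+j}\le 2^{-\rho^j}$ as well. Hence for $j\ge1$, each of the bands $z\pm j$ contains at most $2^{-\rho^{j-1}}|Q|\le 2|P|\cdot2^{-\rho^{j-1}}$ vertices of $P$. For $i=z$ the bound in (iii) is at least $|P|$, so it holds trivially.

\proofpart{Running Time.}
The test in line~\ref{line:test} takes $O(|Q|\log n)$ time. We sort $Q$ by band, and try each occupied band and one band from each gap between occupied bands. Raising the inequalities to the power $g$ turns them into comparisons of $O(\log n)$-bit integers. Every cut shrinks $Q$, so a call on $N$ vertices makes at most $n+N\le 2n$ tests. It thus takes $O(nN\log n)$ time, not counting its recursive calls.

By~\eqref{eq:cut}, the smaller side of a cut has at most $2^{-1/\rho}N\le N/\sqrt2$ vertices. The only other kind of recursive call is on fewer than $N/2$ vertices. So the recursion has depth $O(\log n)$. Again by~\eqref{eq:cut}, the input sizes of the calls at any one depth satisfy $\sum N\le\sum N^\rho\le n^\rho$. The total time is $O(n^{1+\rho}\log^2n)$.
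\end{proof}

We now divide the searches into units of work. A \emph{request} is a triple $(u,t,P)$ with $P\in\cP$ and $L_u(t)\cap P\ne\emptyset$. Its \emph{frontier} and its set of \emph{candidates} are
\[
X=L_u(t)\cap P\qquad\text{and}\qquad S=W_u(i(t))\cap P,
\]
and its \emph{answer} is $\Gamma(X)\cap P$. By~\eqref{eq:window}, both the frontier and the answer are subsets of $S$.

Let $\lambda=1$ in the integer case. In the Boolean case, let $\lambda$ be the least power of two that is at least $2\log n+2$. The \emph{width} of a request is the least power of two $s$ with
\[
s\ge\min\{|P|,\lambda|S|\}.
\]
Note that $1\le s<2|P|$. The next two lemmas say that few requests are wide, and that narrow requests are cheap.

\begin{lemma}\label{lem:width}
For every source $u$ and piece $P$, the widths $s$ of the requests $(u,t,P)$ satisfy $\sum_t s^{2\eps}=O(\ell\cdot|P|^{2\eps})$.
\end{lemma}
\begin{proof}
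Let $f_i$ be the number of vertices of $P$ in band $i$, and put $m_i=\min\{|P|,\lambda f_i\}$. A request with $i(t)=i$ has width $s\le 2(m_i+m_{i+1})$. As $2\eps\le1$, it follows that $s^{2\eps}\le 2(m_i^{2\eps}+m_{i+1}^{2\eps})$. Each $i$ equals $i(t)$ for at most $h$ values of $t$. So Lemma~\ref{lem:cover}(iii) gives
\[
\sum_t s^{2\eps}\le 4h\sum_i m_i^{2\eps}\le 4h\,|P|^{2\eps}\sum_i\min\Big\{1,\ 2\lambda\cdot 2^{-\rho^{|i-z|-1}}\Big\}^{2\eps}.
\]
If $\rho^{|i-z|-1}\ge 2\log(2\lambda)$, then the term for $i$ in the last sum is at most $2^{-\eps\rho^{|i-z|-1}}$. These terms add up to $O(1)$. There are $O(\log\log(4\lambda))=O(\ell)$ other terms, each of which is at most $1$.
\end{proof}

\begin{lemma}\label{lem:batch}
After $O(T(n))$ preprocessing time, the following holds for every piece $P$, width $s$ and integer $1\le q\le\min\{s,|P|\}$. Given the frontiers and candidates of $q$ requests with piece $P$ and width $s$, we can compute their answers in $O(\mu\,|P|\,s\,q^{2\eps})$ time.
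\end{lemma}
\begin{proof}
In both cases we stack the indicator vectors of the frontiers into a $q\times|P|$ matrix, and multiply it by a precomputed matrix that has between $q$ and $2s$ columns. By Lemma~\ref{lem:rect}, this takes the stated time. We then decode each row of the product in $\Ot(|P|)$ time. Since $q\le s$ and $\mu=\Omega(n^{2\eps})$, the decoding takes $\Ot(q|P|)\le O(\mu|P|s)$ time in total. It remains to describe the precomputed matrices and the decoding.

\proofpart{Integer Case.}
For each piece $P$, let $H_P$ be the matrix over $\F_p$ with entries $H_P[v,j]=v^j$ for $v\in P$ and $0\le j<2|P|$. We precompute $A_PH_P$. By Lemmas~\ref{lem:rect} and~\ref{lem:cover}(ii), this takes total time
\[
O\Big(\mu\sum_{P}|P|^{2\rho}\Big)\le O(\mu n^{2\rho})=O(T(n)).
\]
For requests of width $s$ we use the first $s$ columns of $A_PH_P$.

Consider a request with frontier $X$ and candidates $S$. For $v\in P$, let $y_v$ be the number of neighbors of $v$ in $X$. Then $y_v=0$ outside $S$, so the row of the product for this request lists the sums $\sum_{v\in S}y_vv^j$ for $0\le j<s$. As $s\ge|S|$, Lemma~\ref{lem:vand} recovers all $y_v$ modulo $p$. Since $0\le y_v<n<p$, the answer consists of the vertices whose recovered value is nonzero.

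\proofpart{Boolean Case.}
If $s\ge|P|$ we multiply by $A_P$ itself, and there is nothing to decode. So fix $P$ and a width $s<|P|$. Every request of this width has at most $\sigma=s/\lambda$ candidates, and $\sigma$ is a power of two. Let $\mathcal S$ list the nonempty sets $W_u(i)\cap P$ of size at most $\sigma$, over all $u$ and $i$. A vertex lies in two windows of each source, so these sets have total size at most $2n|P|\le 2n^2$.

Say that a map $\phi$ on $P$ \emph{isolates} a pair $(S,v)$, where $v\in S\in\mathcal S$, if $\phi(v')\ne\phi(v)$ for all $v'\in S\setminus\{v\}$. We construct maps $\phi_1,\dots,\phi_\lambda\colon P\to\{0,1\}^{1+\log\sigma}$ such that each pair is isolated by at least one of them. We use the standard method of conditional expectations (compare~\cite{AN96}).

Call a pair \emph{open} if no earlier map isolates it, and suppose that $K$ pairs are open. We fix the next map one output bit at a time. A \emph{collision} is a triple $(S,v,v')$ such that $(S,v)$ is open, $v'\in S\setminus\{v\}$, and $v$ and $v'$ agree on all bits of this map fixed so far. Initially there are at most $K\sigma$ collisions. To fix the next bit, go through the vertices of $P$ in order. Give each vertex a value under which at most half of the collisions between it and the earlier vertices survive. This at least halves the number of collisions. After $1+\log\sigma$ bits at most $K/2$ collisions remain, and so at most $K/2$ pairs remain open. Since $2n^2/2^{\lambda}<1$, no pair is open after $\lambda$ maps.

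To implement the choice of a bit, group the vertices of each $S\in\mathcal S$ by the bits fixed so far. For each group and each value of the new bit, keep two counters: how many vertices have received this value, and how many of those form an open pair with $S$. A vertex is then handled in $\Ot(1)$ time per set containing it. All maps together take $\Ot(n|P|)$ time.

We precompute the Boolean matrix with a row for each $x\in P$ and a column for each pair $(j,\beta)$ with $1\le j\le\lambda$ and $\beta\in\{0,1\}^{1+\log\sigma}$. Its entry is $1$ if $x$ has a neighbor $v\in P$ with $\phi_j(v)=\beta$. It has $2\sigma\lambda=2s$ columns and takes $\Ot(|P|^2)$ time to build. Over all pieces and all $O(\log n)$ widths, the preprocessing takes $\Ot(n\sum_P|P|)\le\Ot(n^{2+\eps})$ time.

In the row of the product for a request, entry $(j,\beta)$ tells us whether the answer contains a vertex that $\phi_j$ maps to $\beta$. The answer is a subset of the candidates $S$, and $S\in\mathcal S$. So if $\phi_j$ isolates $(S,v)$, then entry $(j,\phi_j(v))$ tells us whether $v$ is in the answer. We find such a $j$ for every $v\in S$ by sorting $S$ according to each map.
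\end{proof}

One difficulty is left. The searches reach a given piece at different times, and a search cannot move on until all of its current requests are answered. We must form large batches without waiting forever. To this end we let the searches run asynchronously, and choose the batch sizes so small that the searches cannot all be stuck in incomplete batches.

\thmint*
\thmbool*

\begin{proof}[Proof of Theorems~\ref{thm:int} and~\ref{thm:bool}]
Compute the bands and the pieces, and run the preprocessing of Lemma~\ref{lem:batch}. This takes $O(T(n))$ time. Keep a queue for every piece $P$ and every power of two $s<2|P|$. To \emph{issue} a layer $L_u(t)$ is to put each request $(u,t,P)$ into the queue for its piece and width. For an integer $1\le R\le n$, define the batch sizes
\[
q_R(P,s)=\left\lceil\frac{R\,s\,|P|^{\eps}}{8n^{\rho}}\right\rceil .
\]
We have $q_R(P,s)\le\lceil s/8\rceil\le\min\{s,|P|\}$, as Lemma~\ref{lem:batch} requires. The algorithm maintains the set $U$ of sources whose search is unfinished.

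\medskip
\begin{algorithmic}[1]
\State Let $U=V$, and issue $L_u(0)=\{u\}$ for every $u\in V$
\While{$U\ne\emptyset$}\label{line:round}
  \State Let $R=|U|$
  \While{$|U|>R/2$}
    \State Pick a queue $(P,s)$ holding at least $q_R(P,s)$ requests\label{line:pick}
    \State Remove exactly $q_R(P,s)$ of them, and answer them by Lemma~\ref{lem:batch}\label{line:answer}
    \ForAll{$u$ such that the last pending request $(u,t,\cdot)$ has just been answered}
      \State Let $L_u(t+1)$ be the union of the answers to all $(u,t,\cdot)$, minus $\bigcup_{t'\le t}L_u(t')$\label{line:layer}
      \State Issue $L_u(t+1)$ if it is nonempty, and otherwise remove $u$ from $U$
    \EndFor
  \EndWhile
\EndWhile
\end{algorithmic}

\proofpart{Correctness.}
By Lemma~\ref{lem:cover}(i), the union of the answers to the requests $(u,t,\cdot)$ is exactly $\Gamma(L_u(t))$. So line~\ref{line:layer} computes the next layer correctly, and the layers give all distances.

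We must show that the queue in line~\ref{line:pick} exists. The graph is connected, so every vertex lies in a piece, and every nonempty layer gives rise to a request. Hence each source in $U$ has a pending request, and the queues hold more than $R/2$ requests in total. Suppose that each queue held at most $q_R(P,s)-1$ requests. The powers of two below $2|P|$ sum to less than $4|P|$, so the total would be less than
\[
\sum_{P\in\cP}\sum_{s}\frac{R\,s\,|P|^\eps}{8n^\rho}\le\frac{R}{2n^\rho}\sum_{P\in\cP}|P|^{\rho}\le\frac R2 ,
\]
by Lemma~\ref{lem:cover}(ii). This is a contradiction. Every request is issued only once, so the algorithm terminates.

\proofpart{Running Time.}
Call an iteration of the loop in line~\ref{line:round} a \emph{round}, and fix a round with parameter $R$. We charge the cost of each batch in line~\ref{line:answer} equally to its $q=q_R(P,s)$ requests. By Lemma~\ref{lem:batch}, each of them is charged $O(\mu|P|s\,q^{2\eps-1})$. The definition of $q$ gives
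\[
q^{2\eps-1}\le\left(\frac 8s\cdot\frac nR\cdot\Big(\frac n{|P|}\Big)^{\eps}\right)^{1-2\eps}
\le 8\,s^{2\eps-1}\Big(\frac nR\Big)^{1-2\eps}\Big(\frac n{|P|}\Big)^{\eps},
\]
so the charge is at most
\[
O\left(\mu\,n^{\eps}\Big(\frac nR\Big)^{1-2\eps}|P|^{1-\eps}\,s^{2\eps}\right).
\]
Fix a source and sum over all of its requests, first over $t$ using Lemma~\ref{lem:width}, and then over $P$ using Lemma~\ref{lem:cover}(ii). In this round the source is charged at most
\[
O\left(\ell\,\mu\,n^{\eps}\Big(\frac nR\Big)^{1-2\eps}\sum_{P\in\cP}|P|^{1+\eps}\right)
\le O\left(\ell\,\mu\,n^{1+2\eps}\Big(\frac nR\Big)^{1-2\eps}\right).
\]
Only $R$ sources take part in the round. Its batches therefore cost
\[
O\big(\ell\,\mu\,n^{2}R^{2\eps}\big)=O\left(\ell\cdot T(n)\cdot\Big(\frac Rn\Big)^{2\eps}\right).
\]
The parameter $R$ at least halves from one round to the next, so these costs sum to $O(\ell\cdot T(n))$.

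The remaining work is bookkeeping. To issue a layer, we go through the pieces containing each of its vertices. Over all layers this takes $O(\sum_P|P|)\le O(n^\rho)$ time per source. Finding the candidates and the width of a request, and merging its answer into the next layer, takes $O(|P|)$ time. This is covered by the charge of the request, as $s\ge q$. At the start of each of the $O(\log n)$ rounds we recompute the batch sizes in $\Ot(n^\rho)$ time, since $q_R(P,s)$ is the least integer $q$ with $(8qn)^g\,n\ge(Rs)^g|P|$. We also keep a list of the queues that have reached their batch size, so that line~\ref{line:pick} takes constant time. The total running time is $O(\ell\cdot T(n))$.
\end{proof}

\section{Additional Remarks}

We close with two extensions of Theorem~\ref{thm:int} and with the limits of our method.

\paragraph{Small Integer Weights.}
Suppose that the edges have weights in $\{1,\dots,M\}$, where $M\le n$. Shoshan and Zwick~\cite{SZ99} solve this problem in $\Ot(M\cdot\MM(n))$ time. With the following changes, our algorithm solves it in $O(M\cdot\MM(n))$ time.

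First, encode a length $a$ by the monomial $Y^a$ and an infinite length by $0$. A $(\min,+)$-product with entries $O(r)$ then becomes a product over $\F_p[Y]$ of degree $O(r)$. Its coefficients count inner indices, so a nonzero coefficient stays nonzero modulo $p$. Choose $p$ larger than all degrees that occur. By evaluation and interpolation, such a product costs $O(r)$ times the bound of Lemma~\ref{lem:rect}.

Second, compute all distances up to $2M$ by doubling. A shortest path of length in $(r,2r]$ consists of two paths of length at most $r$ joined by an edge. So the step from $r$ to $2r$ takes two products and $O(r\cdot\MM(n))$ time, and these costs form a geometric series. Let $G'$ be the graph whose edges are the pairs at distance at most $2M$.

Third, redefine the layers as $L_u(t)=\{v: tM\le d(u,v)<(t+1)M\}$. Estimates with additive error $O(gM)$ can be computed deterministically in $\Ot(n^{2+1/g})$ time~\cite{EGN22}. Use bands of width $hM$ for a large enough constant $h$, and let $i(t)=\lfloor(t-2)/h\rfloor$. Then \eqref{eq:lip} and \eqref{eq:window} hold for $G'$, and so do Lemmas~\ref{lem:cover} and~\ref{lem:width}.

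Finally, a request carries the entries $Y^{d(u,x)-tM}$ for $x\in X$, and $A_P$ has the entry $Y^{d(x,v)}$ for each edge $xv$ of $G'$ inside $P$. We apply Lemma~\ref{lem:vand} to each coefficient. The lowest exponent at $v$, plus $tM$, is the length of a walk from $u$ to $v$. If $v\in L_u(t+1)$, then a shortest path to $v$ contains a vertex $x\in L_u(t)$, and $xv$ is an edge of $G'$, so one of these lengths equals $d(u,v)$. Thus $L_u(t+1)$ consists of the unvisited vertices that receive a length below $(t+2)M$. The layer $L_u(0)$ is known from the second step. The scheduling is unchanged, and every cost grows by a factor of $O(M)$.

\paragraph{Counting Shortest Paths.}
Chan, Vassilevska Williams and Xu~\cite{CVX21} count the shortest paths between all pairs, modulo a number of polynomial size, in $\Ot(\MM(n))$ time. Modulo a given prime $p$ with $n<p\le n^{O(1)}$, our algorithm does this in $O(\MM(n))$ time. Assign each edge to exactly one piece containing it, and let $A_P$ record only the edges assigned to $P$. Once the layers are known, run the algorithm a second time, with the path counts of the frontier in place of its indicator vector. The integer case of Lemma~\ref{lem:batch} recovers the whole vector-matrix product over $\F_p$. Adding these vectors over the pieces gives the counts for the next layer.

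\paragraph{What Remains Open.}
Our algorithm computes distances. A single shortest path can then be traced in $O(n)$ time per edge. Computing a successor for \emph{every} pair, however, amounts to finding witnesses for Boolean products~\cite{Sei95,AN96}, and we do not know how to do this with constant overhead.

We also rely on the polynomial slack in Assumption~\ref{ass:growth}. It pays for the approximation, for the overlap of the pieces, and for the small steps. If $T(n)=n^{2+o(1)}$, our theorems do not apply.

Lastly, Theorem~\ref{thm:bool} stops short of a tight equivalence with Boolean matrix multiplication. Its overhead has a single source: a search may take $\Theta(\log\log\log n)$ steps in a piece $P$ whose windows hold more than $|P|/\log n$ vertices, and for these steps hashing saves nothing. Whether \apsp{} can be solved in $O(\BMM(n))$ time is open.

\end{document}
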